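# Efficient Estimation under a Possibly Misspecified Cox Model with $o(n)$ Covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many covariates a Cox regression can adjust for while retaining classical inference on a hazard ratio. Without sparsity, existing guarantees for general covariates require their number $p$ to be $o(\sqrt n)$. We show that the threshold is $p=o(n)$. We start from the joint estimating equations for the regression coefficients and the baseline hazard, and augment both to all orders using about $\log n$ folds. For $p=o(n)$ the resulting estimator of any linear contrast is asymptotically normal, and it is efficient when the Cox model holds. It keeps the $\sqrt n$ rate when $p$ is a small constant multiple of $n$. The covariates may be time-dependent, with an unknown sub-Gaussian distribution. Censoring may depend on them, and the proportional hazards assumption may fail. The estimator is computable in polynomial time. Conversely, if $p/n$ does not tend to zero, no estimator attains the classical efficient limit uniformly.

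**Keywords:** Cross-fitting, Diverging number of covariates, Higher-order bias correction, Least-false parameter, U-statistics.

## 1 Introduction

### 1.1 Background

A Cox regression is often fitted in order to report one hazard ratio, with the remaining covariates included for adjustment. For fixed $p$ the partial likelihood estimator is asymptotically normal (Andersen and Gill, 1982) and efficient (Begun et al., 1983). When proportional hazards fails, it is asymptotically normal around a least-false parameter (Struthers and Kalbfleisch, 1986; Lin and Wei, 1989).

These results rest on a first-order expansion. When $p$ grows, the second-order term is typically of size $p/n$, which is negligible against $n^{-1/2}$ only if $p=o(\sqrt n)$. The inference theory for general covariates stops at this barrier, or else imposes it on the number of nonzero coefficients. At the other end, when $p$ is proportional to $n$, the partial likelihood estimator is biased even for Gaussian covariates (Coolen et al., 2017; Ye et al., 2022). It has remained open how far into the range $\sqrt n\ll p\lesssim n$ any estimator can deliver classical inference for a Cox coefficient.

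### 1.2 Overview of the paper

We show that classical efficient inference is possible if and only if $p=o(n)$.

Our starting point is an idea of Luo, Rava, Bradic and Xu (2023), who studied the marginal structural Cox model with a single binary treatment. They set aside the partial likelihood and worked with the pair of equations for the log hazard ratio and the baseline hazard. These equations are sums of i.i.d. terms, so they can be augmented jointly and cross-fitted, and they define an estimand even under misspecification.

One augmentation leaves a second-order remainder, which in our problem is again the $\sqrt n$ barrier. We therefore repeat it. The joint equations are linear in the baseline hazard and entire in the coefficients, so every correction term can be estimated without bias from independent folds. The main new step is a variance bound showing that about $\log n$ orders of correction can be made with no logarithmic loss.

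Section 2 gives the assumptions and augments the baseline equation. Section 3 develops augmentation to all orders, in a form that also applies to other estimating equations. Section 4 defines the estimator and states its properties, together with the converse. Section 5 is a discussion. All proofs are in the Supplementary Material.

### 1.3 Related work

For Cox models of growing dimension, the normal limits of Cai et al. (2005) and Xia et al. (2023) hold under conditions that imply $p=o(\sqrt n)$. Debiased lasso methods allow $p>n$ but require $o(\sqrt n)$ nonzero coefficients (Fang et al., 2017; Yu et al., 2021; Kong et al., 2021).

For $p$ proportional to $n$, Coolen et al. (2017) and Massa et al. (2024) described overfitting by the replica method, and the latter proposed a numerical bias correction. Ye et al. (2022) and Massa (2025) used Gaussian comparison inequalities. These works concern time-fixed covariates with Gaussian, or asymptotically Gaussian, linear predictors. They do not give efficient inference for a coefficient of order one.

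The same barrier is classical for M-estimators (Portnoy, 1988; He and Shao, 2000). One round of bias correction reaches about $p=n^{2/3}$ (Chang et al., 2023; Lin et al., 2024). Iterated bootstrap corrections reach $p=n^a$ for $a<1$ in suitable parametric models (Koltchinskii, 2022). Chang and Kuchibhotla (2026) reach $p\log^2n=o(n)$ for smooth functionals of a mean, including least squares coefficients. Chen et al. (2024) obtain the $\sqrt n$ rate in generalized linear models with Gaussian covariates and $p$ proportional to $n$.

Several of our tools are borrowed. Estimating the terms of an expansion by U-statistics is the method of higher-order influence functions (Robins et al., 2008; see also Zhou et al., 2021). The link between U-statistics and Gaussian chaos goes back to Dynkin and Mandelbaum (1983). Our recursion over subsets of folds follows color-coding (Alon et al., 1995).

## 2 Jointly Augmented Score

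### 2.1 Model and estimand

We observe $n$ i.i.d. copies of $O=(X,\Delta,Z(\cdot))$. Here $X$ is the follow-up time, $\Delta$ the event indicator, and $Z(t)\in\mathbb R^p$ a left-continuous covariate process observed while the subject is at risk. Let $Y(t)=I(X\ge t)$, $N(t)=I(X\le t,\Delta=1)$ and $F(t)=EN(t)$. Time integrals run over $[0,\tau]$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm of a matrix or multilinear map.

The Cox model states that $N$ has intensity

$$Y(t)\lambda_0(t)\exp\{\beta^{o\top}Z(t)\}\tag{1}$$

given the subject's history. This allows censoring to depend on the covariate history in any way. We do not assume (1) unless we say so. For $l=0,1,2$ define

$$s^{(l)}(t;\beta)=E\{Y(t)Z(t)^{\otimes l}e^{\beta^\top Z(t)}\},\qquad \mu(t;\beta)=s^{(1)}(t;\beta)/s^{(0)}(t;\beta),$$

$$\ell(\beta)=\int\log s^{(0)}(t;\beta)\,dF(t)-\beta^\top E\int Z\,dN .$$

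The function $\ell$ is convex. Let $U=-\nabla\ell$ be the population score and $H(\beta)=\nabla^2\ell(\beta)$ the information.

The dimension and the law of $O$ may change with $n$, subject to the following assumptions with a fixed constant $L\ge1$.

**Assumption 1 (Positivity).** $P(X\ge\tau)\ge1/L$.

**Assumption 2 (Sub-Gaussian Covariates).** For all unit vectors $u$ and all $t\le\tau$,

$$E\big[Y(t)e^{\{u^\top Z(t)\}^2/L^2}\big]\le2,\qquad E\int e^{\{u^\top Z(s)\}^2/L^2}dN(s)\le2 .$$

**Assumption 3 (Identification).** There is $\beta^*$ with $U(\beta^*)=0$, $|\beta^*|\le L$ and $H:=H(\beta^*)\succeq I/L$.

Under (1) we have $\beta^*=\beta^o$. Otherwise $\beta^*$ is the usual least-false parameter. For time-fixed covariates, Assumption 2 holds when $Z$ is a sub-Gaussian vector. The bound on $|\beta^*|$ keeps the variance of the linear predictor bounded, and all $p$ coefficients may be nonzero.

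Our target is $c^\top\beta^*$ for a given unit vector $c$. An example is the coefficient of a treatment whose assignment depends on all the other covariates.

### 2.2 Joint score

For a fixed centering function $\hat\mu(t)$, consider

$$D_1(t;\beta,\Lambda)=dN(t)-Y(t)e^{\beta^\top Z(t)}d\Lambda(t),\qquad D_2(\beta,\Lambda)=\int\{Z(t)-\hat\mu(t)\}D_1(t;\beta,\Lambda).$$

Whatever the centering, $ED_1=0$ and $ED_2=0$ are solved by $\beta^*$ and $d\Lambda^*=dF/s^{(0)}(\cdot\,;\beta^*)$. The influence function of Lin and Wei (1989) and its variance are

$$\varphi(O)=c^\top H^{-1}\int\{Z(t)-\mu(t;\beta^*)\}D_1(t;\beta^*,\Lambda^*),\qquad v^2=E\varphi^2 .$$

Under (1), $v^2=c^\top H^{-1}c$, which is the semiparametric efficiency bound.

### 2.3 Augmented score

Fix $B=B(L)\ge1$ such that $1/B\le s^{(0)}(t;\beta)\le B$ and $|\mu(t;\beta)|\le B$ for all $t$ and all $|\beta|\le L$. Such a constant exists by Section A. Let $\gamma$ be a tuning parameter with

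$$\max(p,\sqrt n)\le\gamma^{17}n,\qquad\gamma\le\gamma_0,\tag{2}$$

where $\gamma_0\le1/20$ is a small constant depending only on $L$. Put

$$K=\lceil\log n\rceil,\quad M=K^2,\quad n_0=\lceil\gamma n\rceil,\quad n_1=\lfloor(1-10\gamma)n/K\rfloor .$$

A *fold* $f$ consists of a main block $I$ of $n_1$ subjects and auxiliary blocks $J_0,\dots,J_M$. Their sizes are $|J_0|=\lceil\gamma n_1\rceil$ and $|J_l|=\lceil\gamma n_1/l^2\rceil$ for $l\ge1$. For any block $J$, let $S_J^{(l)}(t;\beta)$ and $\bar N_J(t)$ be the sample versions of $s^{(l)}(t;\beta)$ and $F(t)$.

Breslow's estimator solves the first equation by dividing by a risk-set sum. We solve it by repeated augmentation instead. Start from $d\Lambda=d\bar N_{J_0}/B$, and for $l=M,\dots,1$ add to the current $d\Lambda$ the residual $\{d\bar N_{J_0}-S^{(0)}_{J_l}d\Lambda\}/B$. The result is

$$d\Lambda_f(t;\beta)=R_f(t;\beta)\,d\bar N_{J_0}(t),\qquad R_f(t;\beta)=\frac1B\sum_{k=0}^M\prod_{l=1}^k\Big\{1-\frac{S^{(0)}_{J_l}(t;\beta)}B\Big\}.$$

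Inserting this in the second equation gives the score of the fold,

$$U_f(\beta)=\frac1{n_1}\sum_{i\in I}D_{2i}\{\beta,\Lambda_f(\cdot\,;\beta)\}.\tag{3}$$

Unlike the partial likelihood score, $U_f$ is an entire function of $\beta\in\mathbb C^p$. Let $\mathcal N$ be the set of points $\beta+x$ with $\beta\in\mathbb R^p$, $|\beta|\le L$, $x\in\mathbb C^p$ and $|x|\le r_0$.

**Lemma 1.** *There are $r_0,C>0$, depending only on $L$, such that the following holds under Assumptions 1–3 and (2) for large $n$. For every nonrandom $\hat\mu$ with $\sup_t|\hat\mu(t)|\le B$, every $\beta\in\mathcal N$ and every real unit vector $u$,*

$$|EU_f(\beta)-U(\beta)|\le n^{-2},\qquad E\big|u^\top\{U_f(\beta)-EU_f(\beta)\}\big|^2\le C/(\gamma n_1).$$

## 3 Augmentation to All Orders

Given pilot estimates $\hat\beta$ and $\hat H$ from separate data, set

$$T_f(x)=x+\hat H^{-1}U_f(\hat\beta+x).\tag{4}$$

The correction that $\hat\beta$ needs is, up to a negligible error, a fixed point of the mean of $T_f$. The usual one-step estimator approximates this point by the average of the $T_f(0)$.

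More generally, let $T_1,\dots,T_K$ be i.i.d. random maps with Taylor series $T_f(x)=\sum_{j\ge0}A_{f,j}[x,\dots,x]$, where $A_{f,j}:(\mathbb R^p)^j\to\mathbb R^p$ is symmetric and $j$-linear. Put $A_j=EA_{f,j}$ and $T(x)=\sum_jA_j[x,\dots,x]$. Substituting the equation $x=T(x)$ into itself gives

$$x=A_0+A_1[A_0]+A_1[A_1[A_0]]+A_2[A_0,A_0]+\cdots,$$

with one term for each rooted plane tree. We estimate a term without bias by assigning distinct folds to the vertices of its tree, and we average over all assignments.

Explicitly, for nonempty $S\subset\{1,\dots,K\}$ define recursively

$$x_S=\sum_{f\in S}\sum_{j\ge0}\sum_{(S_1,\dots,S_j)}A_{f,j}[x_{S_1},\dots,x_{S_j}],\qquad\hat x=\sum_S\frac{x_S}{(K)_{|S|}}.\tag{5}$$

The inner sum runs over ordered partitions of $S\setminus\{f\}$ into $j$ nonempty sets, so that $x_{\{f\}}=T_f(0)$. We write $(K)_k=K!/(K-k)!$.

**Theorem 1 (All-Order Augmentation).** *There are absolute constants $\epsilon_0,C>0$ with the following property. Let $\rho,\sigma>0$ and $0<\epsilon\le\epsilon_0$. Suppose that for all $j\ge0$ and all unit vectors $u_0,\dots,u_j$,*

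1. $\|A_j\|\le\epsilon\rho^{1-j}$;
2. $\operatorname{Var}(u_0^\top A_{f,j}[u_1,\dots,u_j])\le\sigma^2(2\rho)^{-2j}$;
3. $\sigma^2(p+K)/K\le\epsilon^2\rho^2$.

*Then $T$ has a fixed point $x^*$ with $|x^*|\le2\epsilon\rho$, and for every unit vector $c$,*

$$|Ec^\top(\hat x-x^*)|\le\rho(4\epsilon)^{K+1},\qquad\operatorname{Var}\Big[c^\top\Big\{\hat x-\frac1K\sum_{f=1}^KT_f(0)\Big\}\Big]\le\frac{C\epsilon^2\sigma^2}K .$$

When the folds have about $n/K$ subjects each, $\sigma^2/K$ is of order $1/n$. Condition 3 then asks only that $(p+K)/n$ be small.

The theorem does not require the empirical tensors $A_{f,j}$ to be close to $A_j$ in operator norm, which typically fails in this range of $p$. The variance of $\hat x$ depends only on their means and covariances. We may therefore replace them by Gaussian tensors, whose operator norms are small.

Theorem 1 is not specific to survival data.

**Corollary 1.** *Let $\psi(O;\theta)\in\mathbb C^p$ be holomorphic on the complex ball $|\theta-\theta^*|<1/L$ and real for real $\theta$, with $E\psi(O;\theta^*)=0$. Suppose that $E|u^\top\psi(O;\theta)|^2\le L$ on this ball for all real unit $u$, and that $J=\partial_\theta E\psi(O;\theta^*)$ satisfies $\|J^{-1}\|\le L$. Suppose that $o(n)$ of the observations provide pilots with $|\hat\theta-\theta^*|+\|\hat J-J\|=o_p(1)$.*

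*Split the other observations into $K=\lceil\log n\rceil$ equal folds, and let $T_f(x)$ be the average over fold $f$ of $x-\hat J^{-1}\psi(O;\hat\theta+x)$. If $p=o(n)$, then*

$$c^\top(\hat\theta+\hat x-\theta^*)=-\frac1n\sum_{i=1}^nc^\top J^{-1}\psi(O_i;\theta^*)+o_p(n^{-1/2}).$$

For example, this covers misspecified least squares with sub-Gaussian covariates, a well-conditioned Gram matrix and a response with bounded fourth moment. The pilots can be the least squares fit and the negative sample Gram matrix from $\lceil\sqrt{np}\,\rceil$ observations.

## 4 Asymptotic Properties

### 4.1 Estimation

The pilots use six disjoint sets $I_1,\dots,I_6$ of $n_0$ subjects each. Let $\hat\beta$ minimize over $|\beta|\le L$ the convex function

$$\ell_n(\beta)=\frac1{n_0}\sum_{i\in I_1}\int\Big[\log\max\{S^{(0)}_{I_2}(t;\beta),1/B\}-\beta^\top Z_i(t)\Big]dN_i(t).$$

Let $\hat s(t)=\max\{S^{(0)}_{I_3}(t;\hat\beta),1/B\}$. Let $\hat\mu(t)$ be the projection of $S^{(1)}_{I_3}(t;\hat\beta)/\hat s(t)$ onto the ball of radius $B$.

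Arrange $I_4,I_5,I_6$ into $n_0$ disjoint triples $(i,j,k)$. With $w_j(t)=Y_j(t)e^{\hat\beta^\top Z_j(t)}/\hat s(t)$, put

$$\hat H=\frac1{2n_0}\sum_{(i,j,k)}\int\min\{w_j(t)w_k(t),\gamma^{-4}\}\{Z_j(t)-Z_k(t)\}^{\otimes2}dN_i(t).$$

> **Algorithm 1: Cox estimator augmented to all orders**
>
> 1. Divide the sample into six pilot sets and $K$ folds, and discard any remaining subjects. For large $n$ the sizes above add up to at most $n$.
> 2. Compute $\hat\beta$, $\hat\mu$ and $\hat H$. If $\hat H$ is singular, return $\hat\beta$.
> 3. For each fold, form $U_f$ by (3) and $T_f$ by (4).
> 4. Compute $\hat x$ by (5), and return $\tilde\beta=\hat\beta+\hat x$.

No tensor needs to be stored. Work in the commutative algebra generated by symbols $z_1,\dots,z_K$ with $z_f^2=0$. Then $x_S$ is the coefficient of $\prod_{f\in S}z_f$ in the solution of $x=\sum_fz_fT_f(x)$, which is reached after $K$ iterations from zero. A product in this algebra costs $O(3^K)=O(n^{1.1})$ operations, and exponentials reduce to finite sums. The algorithm thus runs in time polynomial in $n$.

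To estimate $v^2$, let $\hat v^2$ be the average, over all subjects $i$ in the $K$ main blocks, of

$$\big[c^\top\hat H^{-1}D_{2i}\{\hat\beta,\Lambda_f(\cdot\,;\hat\beta)\}\big]^2,$$

where $f$ is the fold containing $i$.

### 4.2 Asymptotic properties and inference

Limits below are taken along arbitrary sequences of laws satisfying Assumptions 1–3, and arbitrary unit vectors $c$. They are therefore uniform over that class.

**Theorem 2 (Root-$n$ Rate).** *Suppose that $p\le\gamma_0^{17}n$, and take $\gamma=\gamma_0$. There is an event, determined by the pilot data and with probability tending to one, on which*

$$E\big[\{c^\top(\tilde\beta-\beta^*)\}^2\mid\text{pilot data}\big]\le C/n .$$

*The constant $C$ depends only on $L$.*

**Theorem 3 (Asymptotic Normality and Efficiency).** *Suppose that $p=o(n)$, and take $\gamma\to0$ satisfying (2). Then*

$$c^\top(\tilde\beta-\beta^*)=\frac1n\sum_{i=1}^n\varphi(O_i)+o_p(n^{-1/2}),\qquad\hat v^2-v^2=o_p(1).$$

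*If $v$ is bounded away from zero, then $\sqrt n\,c^\top(\tilde\beta-\beta^*)/\hat v\overset d\to N(0,1)$. Under the Cox model (1) this condition holds, and $c^\top\tilde\beta$ attains the efficient variance $c^\top H^{-1}c$.*

Thus $c^\top\tilde\beta\pm1.96\,\hat v/\sqrt n$ is an asymptotic 95% confidence interval, with the length given by the classical formula.

The condition $p=o(n)$ cannot be weakened, even if the covariate law and the baseline hazard are known. Let $P_\beta$ be the Cox model with time-fixed $Z\sim N(0,I_p)$, $\lambda_0\equiv1$, and censoring only at $\tau=1$. For $|\beta|\le2$ these laws satisfy Assumptions 1–3 with an absolute constant $L$. Let $v(\beta)^2$ be the efficient variance for $\beta_1$ under $P_\beta$.

**Theorem 4 (Necessity).** *If $\limsup p/n>0$, no sequence of estimators $\check\beta_1$ satisfies*

$$\sup_{|\beta|\le2}\ \sup_{y\in\mathbb R}\ \big|P_\beta\{\sqrt n(\check\beta_1-\beta_1)/v(\beta)\le y\}-\Phi(y)\big|\to0,$$

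*where $\Phi$ is the standard normal distribution function.*

## 5 Discussion

Theorems 3 and 4 identify $p=o(n)$ as the exact range in which a Cox coefficient can be estimated with its classical efficient distribution. The upper bound needs no sparsity, no model for the covariates or the censoring, and no smoothness of the baseline hazard. It also holds for the least-false parameter when proportional hazards fails.

The results are asymptotic. The exponent in (2), the sample fractions and the use of a known bound $L$ were chosen to keep the proofs short. The constant $\gamma_0^{17}$ is very small, and we report no numerical work. A version for moderate samples would need more economical pilots.

When $p$ is proportional to $n$, we prove a rate but no limit distribution. The best variance in that regime, and the largest ratio $p/n$ that permits the $\sqrt n$ rate, remain open. Assumption 2 also excludes factors with very many rare levels.

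# Supplementary Materials

Section A collects notation and basic bounds. Section B proves Theorem 1 and its corollary. Section C proves the asymptotic results for the Cox model.

## A Notation and Basic Bounds

The letter $C$ denotes constants that depend only on $L$, and in particular not on $\gamma$. In the proof of Theorem 1 they are absolute. Throughout, $n$ is large. By (2),

$$(p+K)/n_0\le2\gamma^{16},\qquad\gamma^{16}n_0\ge\sqrt n,\qquad Kn_1\ge n/3.\tag{A.1}$$

**Moments.** Assumption 2 gives, for each fixed $q$, real unit $u$ and complex $|\beta|\le L+1$,

$$E\big[Y(t)\{1+|u^\top Z(t)|\}^qe^{q|\beta^\top Z(t)|}\big]\le C_q,\qquad E\int|u^\top Z|^qdN\le C_q.\tag{A.2}$$

For real $|\beta|\le L$, Jensen's inequality and Assumption 1 give

$$s^{(0)}(t;\beta)\ge L^{-1}\exp[-L\,E\{Y(t)|\beta^\top Z(t)|\}]\ge1/C .$$

Together with (A.2), this shows that $B$ exists.

Put $\omega(t;\beta)=1-s^{(0)}(t;\beta)/B$. It lies in $[0,1-B^{-2}]$ for real $|\beta|\le L$. By (A.2), a complex shift $x$ with $|x|\le1$ changes $s^{(0)}$ by at most $C|x|$. We can therefore fix $r_0\le1$ such that, on $\mathcal N$,

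$$|\omega|\le\vartheta:=1-B^{-2}/2,\qquad|s^{(0)}|\ge1/(2B).\tag{A.3}$$

Hence $\mu(t;\cdot)$ and $U$ are holomorphic on $\mathcal N$, with norms at most $C$.

**Cauchy estimates.** Let $g$ be holomorphic on the closed complex ball of radius $r$ about $\beta$, with symmetric Taylor coefficients $a_j$. For $j\ge1$ and real unit vectors $u_l$,

$$a_j[u_1,\dots,u_j]=\frac{(j/r)^j}{j!}\int_{[0,2\pi]^j}g\Big(\beta+\frac rj\sum_le^{\mathrm i\theta_l}u_l\Big)e^{-\mathrm i\sum_l\theta_l}\frac{d\theta}{(2\pi)^j}.$$

Since $j^j/j!\le e^j$,

$$|a_j[u_1,\dots,u_j]|\le(e/r)^j\sup|g|.\tag{A.4}$$

For random $g$, Minkowski's inequality gives (A.4) with $L^2(P)$ norms on both sides, the supremum being taken outside the norm. The formula also shows that Taylor coefficients commute with expectation.

It follows that $U$, $H(\cdot)$, $\mu(t;\cdot)$ and $s^{(0)}(t;\cdot)$ are $C$-Lipschitz within distance $r_0/2$ of the real ball $|\beta|\le L$. So for some $r_1>0$ depending only on $L$,

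$$H(\beta)\succeq I/(2L)\qquad\text{for real }|\beta-\beta^*|\le r_1.\tag{A.5}$$

By convexity, $\ell(\beta)-\ell(\beta^*)\ge|\beta-\beta^*|^2/C$ whenever $|\beta|\le L$.

**Standard inequalities.** We use the following three facts (Vershynin, 2018, Chapters 2, 4 and 8; Ledoux and Talagrand, 1991, Chapter 4).

- **(F1) Dudley's inequality.** If a continuous process on $\{|\beta|\le L\}\subset\mathbb R^p$ has increments of sub-Gaussian norm at most $a|\beta-\beta'|$, then its oscillation is at most $Ca\sqrt{p+\log n}$ with probability at least $1-2/n$.
- **(F2) Bernstein's inequality on a net.** Let $W$ be a random symmetric $p\times p$ matrix such that $u^\top Wu$ has sub-exponential norm at most $a$ for all unit $u$. Suppose $y=(p+\log n)/n_0\le1$. The average of $n_0$ independent copies is within $Ca\sqrt y$ of $EW$ in operator norm, with probability at least $1-2/n$.
- **(F3) Symmetrization and contraction.** If $g$ is $a$-Lipschitz with $g(0)=0$, and $\mathbb P$ is the empirical law of $n_0$ independent copies of $V$, then $E\sup_{|\beta|\le L}|(\mathbb P-P)g(\beta^\top V)|\le4aL(E|V|^2/n_0)^{1/2}$.

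## B Proof of All-Order Augmentation

### B.1 Proof of Theorem 1

*Step 1: trees and bias.* Identify a map $T$ with its sequence of coefficients, and put $|T|_\rho=\sup_j\rho^{j-1}\|A_j\|$. Condition 1 says that $|T|_\rho\le\epsilon$.

Take a rooted plane tree with $k$ vertices, numbered in depth-first order, and maps $T^{(1)},\dots,T^{(k)}$. At vertex $l$, which has $d_l$ children, apply the coefficient of degree $d_l$ of $T^{(l)}$ to the values of the children. Let $P_k(T^{(1)},\dots,T^{(k)})$ be the value at the root, summed over all such trees.

The map $P_k$ is $k$-linear. There are at most $4^{k-1}$ trees, and $\sum_l(1-d_l)=1$. Hence

$$|P_k(T^{(1)},\dots,T^{(k)})|\le\rho\,4^{k-1}\prod_l|T^{(l)}|_\rho.\tag{B.1}$$

For $\epsilon\le1/8$ the series $x^*=\sum_{k\ge1}P_k(T,\dots,T)$ converges absolutely, tree by tree, and $|x^*|\le2\epsilon\rho$. Grouping the trees by the degree of the root gives $x^*=T(x^*)$.

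By induction, $x_S$ is the sum of the root values of all plane trees labeled bijectively by $S$. Therefore

$$\hat x=\sum_{k=1}^KV_k,\qquad V_k=\frac1{(K)_k}\sum_{f_1,\dots,f_k\ \text{distinct}}P_k(T_{f_1},\dots,T_{f_k}).$$

Independence and multilinearity give $EV_k=P_k(T,\dots,T)$. The bias bound follows by summing (B.1) over $k>K$. Also $V_1=K^{-1}\sum_fT_f(0)$, so it remains to bound $\operatorname{Var}(c^\top V_k)$ for $k\ge2$.

*Step 2: a Gaussian counterpart.* Only coefficients of degree less than $K$ enter $V_k$. We discard the others and work in a finite-dimensional normed space. Let $G$ be a centered Gaussian vector in this space with the same covariance as $T_1$, and let $G_j$ be its component of degree $j$.

The dual unit ball is the convex hull of the functionals $A\mapsto\rho^{j-1}u_0^\top A_j[u_1,\dots,u_j]$ with unit vectors $u_l$. Condition 2 and the triangle inequality in $L^2$ thus give

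$$E\lambda(G)^2\le\|\lambda\|^2\sigma^2/\rho^2\quad\text{for every linear functional }\lambda.\tag{B.2}$$

The unit sphere has a $1/(2j+2)$-net with at most $(4j+5)^p$ points. The norm of a $(j+1)$-linear form is at most twice its maximum over tuples from this net. A maximum of $m$ absolute values of centered Gaussian variables, each with variance at most one, has $L^{2K}$ norm at most $C\sqrt{\log m+K}$. So

$$\rho^{j-1}(E\|G_j\|^{2K})^{1/(2K)}\le C\frac\sigma\rho\,2^{-j}\sqrt{p(j+1)\log(4j+5)+K}.$$

Summing over $j$ and using condition 3, we obtain an absolute constant $C_1\ge1$ with

$$(E|G|_\rho^{2K})^{1/(2K)}\le C_1\epsilon\sqrt K.\tag{B.3}$$

*Step 3: the Hoeffding components.* Let $h$ be the symmetrization of $c^\top P_k$. It satisfies the bound (B.1). Since $h$ is multilinear, the Hoeffding decomposition of the U-statistic $c^\top V_k$ gives

$$\operatorname{Var}(c^\top V_k)=\sum_{r=1}^k\binom kr^2\binom Kr^{-1}\delta_r^2,\qquad\delta_r^2=E\,h(T_1-T,\dots,T_r-T,T,\dots,T)^2.\tag{B.4}$$

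Write $G=\sum_lg_lE_l$ with independent standard normal $g_l$ and nonrandom $E_l$. Define the symmetric array

$$b_{l_1\dots l_r}=h(E_{l_1},\dots,E_{l_r},T,\dots,T).$$

The number $\delta_r^2$ depends on the law of $T_1-T$ only through its covariance. Hence $\delta_r^2=\sum b_{l_1\dots l_r}^2$.

For any symmetric array $a$ of order $m$,

$$E\Big(\sum a_{l_1\dots l_m}g_{l_1}\cdots g_{l_m}\Big)^2\ge m!\sum a_{l_1\dots l_m}^2,$$

because the right side is the squared norm of the projection onto the Hermite polynomials of degree $m$. Apply this with $m=r-1$ to each slice $b_{l\,\cdot\,\dots\,\cdot}$, and sum over $l$. With $G'$ an independent copy of $G$, we get

$$(r-1)!\,\delta_r^2\le E\,h(G',\underbrace{G,\dots,G}_{r-1},T,\dots,T)^2 .$$

Given $G$, the expression inside the square is a linear functional of $G'$. By (B.1) its norm is at most $\rho\,4^{k-1}|G|_\rho^{r-1}\epsilon^{k-r}$. Now (B.2) and (B.3) yield

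$$(r-1)!\,\delta_r^2\le\sigma^2(4C_1\epsilon)^{2(k-1)}K^{r-1}.$$

*Step 4: summation.* For $r\le K$ we have $(K)_r/K^r\ge r!/r^r\ge e^{-r}$, so $\binom Kr^{-1}\le r!\,(e/K)^r$. Substituting in (B.4),

$$\operatorname{Var}(c^\top V_k)\le\frac{\sigma^2}K(4C_1\epsilon)^{2(k-1)}\sum_{r=1}^k\binom kr^2re^r\le\frac{\sigma^2}K\,k(4e)^k(4C_1\epsilon)^{2(k-1)}.$$

For small enough $\epsilon_0$, the square roots of these bounds sum over $k\ge2$ to at most $C\epsilon\sigma/\sqrt K$. ∎

### B.2 Proof of Corollary 1

Choose a deterministic $\rho\to0$ such that $(p+K)/n\le\rho^4$ and the pilot error is at most $\rho^2$ with probability tending to one. Condition on such pilots.

Apply (A.4) on the ball of radius $1/(2L)$ about $\hat\theta$. It gives $|A_0|+\|A_1\|\le C\rho^2$ and $\|A_j\|\le C(2eL)^j$ for $j\ge2$. Its $L^2$ version gives condition 2 with $\sigma^2=CK/n$. So Theorem 1 applies with $\epsilon=C\rho$.

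The point $\hat\theta+x^*$ is a zero of $E\psi$ within $C\rho^2$ of $\theta^*$. It equals $\theta^*$, because the Jacobian on that neighborhood is within $C\rho^2$ of $J$. Thus $c^\top(\hat\theta+\hat x-\theta^*)$ equals the centered average of $-c^\top\hat J^{-1}\psi(O_i;\hat\theta)$ over the folds, up to $o_p(n^{-1/2})$.

By (A.4) in $L^2$, this summand is within $C\rho^2$ of $-c^\top J^{-1}\psi(O_i;\theta^*)$ in $L^2$. The folds contain all but $o(n)$ observations, so Chebyshev's inequality completes the proof. ∎

## C Proof of Asymptotic Results

### C.1 Proof of main results

We need one further lemma. It is proved in Section C.2, together with Lemma 1.

**Lemma 2.** *Under Assumptions 1–3 and (2), there is an event $\mathcal G$, determined by the pilot data and with $P(\mathcal G)\to1$, on which*

$$|\hat\beta-\beta^*|\le C\gamma^2,\qquad\|\hat H-H(\hat\beta)\|\le C\gamma^4 .$$

*Moreover, $\zeta:=\int|\hat\mu(t)-\mu(t;\hat\beta)|^2dF(t)$ satisfies $E\zeta\le C\gamma^{16}$.*

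We also record two facts from the proof of Lemma 1. Let $r(t;\beta)=ER_f(t;\beta)=(1-\omega^{M+1})/s^{(0)}$. For $\beta\in\mathcal N$ and nonrandom $g$, the variable $\int g\,(d\Lambda_f-r\,dF)$ has mean zero, and

$$E\Big|\int g\,(d\Lambda_f-r\,dF)\Big|^2\le\frac C{\gamma n_1}\int|g|^2dF.\tag{C.1}$$

Second, for any vector $u$, rearranging (3) gives

$$u^\top U_f(\beta)=\frac1{n_1}\sum_{i\in I}\varphi_{u,\beta}(O_i)-\int Q\,(d\Lambda_f-r\,dF),\tag{C.2}$$

where

$$\varphi_{u,\beta}=\int u^\top(Z-\hat\mu)\,(dN-Ye^{\beta^\top Z}r\,dF),\qquad Q=u^\top(S_I^{(1)}-\hat\mu S_I^{(0)}).$$

**Proof of Theorem 2.** We allow any $\gamma$ satisfying (2), since the same calculation is needed for Theorem 3. Condition on pilot data in $\mathcal G$. For small $\gamma_0$, (A.5) gives $\|\hat H^{-1}\|\le4L$. The maps $T_f$ are i.i.d., and their mean is $T(x)=x+\hat H^{-1}\bar U(\hat\beta+x)$, where $\bar U=EU_f$.

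Lemmas 1 and 2, together with (A.4), give

$$|A_0|\le C\gamma^2,\qquad\|A_1\|\le\|I-\hat H^{-1}H(\hat\beta)\|+Cn^{-2}\le C\gamma^4,\qquad\|A_j\|\le C(e/r_0)^j\quad(j\ge2).$$

Take $\rho=\gamma$, with $\gamma_0\le r_0/(2e)$. Then condition 1 of Theorem 1 holds with $\epsilon=C\gamma$. Lemma 1 and the $L^2$ version of (A.4) give condition 2 with $\sigma^2=C/(\gamma n_1)$.

By (A.1), $\sigma^2/K\le C/(\gamma n)$ and $\sigma^2(p+K)/K\le C\gamma^{16}$. So condition 3 holds after enlarging the constant in $\epsilon$. Finally, decrease $\gamma_0$ so that $\epsilon\le\min\{\epsilon_0,1/(4e)\}$. The bias in Theorem 1 is then at most $e^{-K}\le1/n$.

The fixed point satisfies $\bar U(\hat\beta+x^*)=0$ and $|\hat\beta+x^*-\beta^*|\le C\gamma^2\le r_1$. By (A.5) and Lemma 1,

$$|\hat\beta+x^*-\beta^*|\le2L\,|U(\hat\beta+x^*)|\le2Ln^{-2}.$$

With $\hat u=\hat H^{-1}c$, Theorem 1 now yields

$$c^\top(\tilde\beta-\beta^*)=\frac1K\sum_{f=1}^K\hat u^\top\{U_f(\hat\beta)-\bar U(\hat\beta)\}+\mathrm{Rem},\qquad E(\mathrm{Rem}^2)\le\frac{C\gamma}n.\tag{C.3}$$

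By Lemma 1 the first term has variance at most $C/(\gamma n)$. Taking $\gamma=\gamma_0$ proves the theorem. ∎

**Proof of Theorem 3.** We keep the same conditioning. Since $\gamma\to0$, the remainder in (C.3) is $o_p(n^{-1/2})$.

Apply (C.2) with $u=\hat u$ and $\beta=\hat\beta$, and write $\hat\varphi=\varphi_{\hat u,\hat\beta}$. The mean of $Q(t)$ is $s^{(0)}(t;\hat\beta)\,\hat u^\top\{\mu(t;\hat\beta)-\hat\mu(t)\}$, and its variance is at most $C/n_1$. Therefore

$$E\int Q^2dF\le C(\zeta+1/n_1).$$

The last terms in (C.2) are centered and independent across folds. By (C.1), applied given the main block, their average has variance at most $C(\zeta+1/n_1)/(\gamma n)$. This is $o_p(1/n)$, by Lemma 2 and because $\gamma n_1\to\infty$.

What remains of (C.3) is the average of $\hat\varphi(O_i)-E\hat\varphi$ over the $Kn_1$ subjects in the main blocks. We compare $\hat\varphi$ with $\varphi$ one factor at a time. Lemma 2 and Section A show that each of

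$$|\hat u-H^{-1}c|,\qquad\sup_t|r(t;\hat\beta)-1/s^{(0)}(t;\beta^*)|,\qquad\sup_t\big\|Y(t)(e^{\hat\beta^\top Z(t)}-e^{\beta^{*\top}Z(t)})\big\|_{L^4}$$

is at most $C\gamma^2$. They also give $\int|\hat\mu-\mu(\cdot\,;\beta^*)|^2dF\le C(\zeta+\gamma^4)$. Since $dN$ and $dF$ have total mass at most one, the Cauchy–Schwarz inequality and (A.2) imply

$$E(\hat\varphi-\varphi)^2\le C(\zeta+\gamma^4)=o_p(1).\tag{C.4}$$

As $E\varphi=0$, we may replace $\hat\varphi-E\hat\varphi$ by $\varphi$ at a cost of $o_p(n^{-1/2})$. Unconditionally, the average of $\varphi$ over the main blocks differs from its average over all subjects by a term with variance $v^2\{1/(Kn_1)-1/n\}=o(1/n)$. This proves the expansion.

By (A.2), $E\varphi^4\le C$. Lyapunov's theorem therefore gives the normal limit when $v$ is bounded away from zero.

Let $\tilde\varphi_i$ be the quantity that is squared in the definition of $\hat v^2$. Applying (C.1) given $O_i$ shows that $E\{\tilde\varphi_i-\hat\varphi(O_i)\}^2\le C/(\gamma n_1)$. With (C.4), the average of $\{\tilde\varphi_i-\varphi(O_i)\}^2$ is $o_p(1)$. The average of $\varphi(O_i)^2$ is $v^2+o_p(1)$ by the fourth moment bound. Hence $\hat v^2-v^2=o_p(1)$.

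Under (1), $D_1(\cdot\,;\beta^*,\Lambda^*)$ is a martingale increment. The martingale isometry then gives $v^2=c^\top H^{-1}c\ge1/C$. ∎

**Proof of Theorem 4.** Under $P_\beta$, the weighted law of $Z$ in the risk set at time $t$ has density proportional to $\exp(-|z|^2/2+\beta^\top z-te^{\beta^\top z})$. Its component orthogonal to $\beta$ is standard normal and independent of the component along $\beta$.

Hence the information has eigenvalue $D(|\beta|)$ on the orthogonal complement of $\beta$, where

$$D(y)=E\{1-\exp(-e^{y\xi})\},\qquad\xi\sim N(0,1),$$

is the event probability. Its remaining eigenvalue is a positive continuous function of $|\beta|$. This verifies Assumption 3, and Assumptions 1 and 2 are immediate. It also shows that $v(\beta)^{-2}\to d:=D(1)$ when $|\beta|\to1$ and $\beta_1\to0$.

Pass to a subsequence along which $q=\lfloor\kappa n\rfloor\le p-1$ for a fixed $\kappa\in(0,1)$. For $j=0,1$, let $Q_j$ be the law of the sample when

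$$\beta=(j/\sqrt n,\ b,\ 0),\qquad b\sim N(0,I_q/q).$$

If an estimator as in the theorem existed, $\sqrt{nd}\,\check\beta_1$ would converge in law to $N(0,1)$ under $Q_0$ and to $N(\sqrt d,1)$ under $Q_1$. The Kullback–Leibler divergence between these limits is $d/2$. We show that the data carry less information than this.

Let $\mathbf a\in\mathbb R^n$ be the first column of the design. Let $\mathbf W$, with rows $W_i$, consist of the next $q$ columns. Put $w=\mathbf W^\top\mathbf a/n$, and fix $s>0$.

Given the design, $Q_1$ can be generated by drawing $b\sim N(sw/\sqrt n,I_q/q)$ and using the coefficient vector $(1/\sqrt n,\ b-sw/\sqrt n,\ 0)$. For the same $b$, the linear predictor of subject $i$ then exceeds its value under $Q_0$ by

$$\eta_i=(a_i-sW_i^\top w)/\sqrt n .$$

For a censored exponential observation, the divergence from a given law to the law with log hazard increased by $\eta$ is $P(\Delta=1)(e^\eta-1-\eta)$. The chain rule for $b$ and the outcomes, followed by data processing, gives

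$$\mathrm{KL}(Q_0,Q_1\mid\text{design})\le\frac{qs^2|w|^2}{2n}+\sum_{i=1}^nD\Big(\frac{|W_i|}{\sqrt q}\Big)(e^{\eta_i}-1-\eta_i).\tag{C.5}$$

In probability, $\max_i\big||W_i|^2/q-1\big|\to0$ and $\|\mathbf W\mathbf W^\top/n\|$ is bounded. Moreover,

$$\operatorname{tr}(\mathbf W\mathbf W^\top)/n^2\to\kappa,\qquad\operatorname{tr}\{(\mathbf W\mathbf W^\top)^2\}/n^3\to\kappa(1+\kappa).$$

Given $\mathbf W$, the vector $\eta=n^{-1/2}(I-s\mathbf W\mathbf W^\top/n)\mathbf a$ is Gaussian. It follows that, in probability,

$$\max_i|\eta_i|\to0,\qquad|w|^2\to\kappa,\qquad|\eta|^2\to1-2s\kappa+s^2\kappa(1+\kappa).$$

The right side of (C.5) therefore converges in probability to

$$\frac d2-s\kappa d+\frac{s^2}2\{\kappa^2+d\kappa(1+\kappa)\}.$$

Choose $s$ small enough that this limit is less than some $d'<d/2$.

The design has the same law under $Q_0$ and $Q_1$. Condition both laws on the design event that the right side of (C.5) is at most $d'$. This event has probability tending to one, so the weak limits of $\sqrt{nd}\,\check\beta_1$ do not change. The conditioned laws have divergence at most $d'$. Divergence decreases under measurable maps and is lower semicontinuous under weak convergence. Hence $d/2\le d'$, a contradiction. ∎

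### C.2 Proof of lemmas

**Proof of Lemma 1.** Fix $t$ and $\beta\in\mathcal N$, and put $\omega_l=1-S^{(0)}_{J_l}/B$. These variables are independent with mean $\omega$. By (A.2), $E|\omega_l-\omega|^2\le Cl^2/(\gamma n_1)$. Summing a geometric series gives $ER_f=r=(1-\omega^{M+1})/s^{(0)}$, and $|r|\le C$ by (A.3).

Since $M^2/(\gamma n_1)\to0$, we have $E|\omega_l|^2\le\vartheta_1^2$ for all $l\le M$, where $\vartheta_1=(1+\vartheta)/2<1$. A telescoping sum then gives

$$\operatorname{Var}\Big(\prod_{l\le k}\omega_l\Big)=\prod_{l\le k}E|\omega_l|^2-|\omega|^{2k}\le\frac{Ck^3\vartheta_1^{2(k-1)}}{\gamma n_1}.$$

Summing the square roots over $k$, we obtain $E|R_f-r|^2\le C/(\gamma n_1)$, uniformly in $t$.

Now write

$$\int g\,(d\Lambda_f-r\,dF)=\int g\,(R_f-r)\,d\bar N_{J_0}+\int g\,r\,d(\bar N_{J_0}-F).$$

Both terms are centered. In the first, $d\bar N_{J_0}$ has mass at most one and is independent of $R_f$. Its second moment is therefore at most $\int|g|^2E|R_f-r|^2dF$. The second term is a centered average over $J_0$, with second moment at most $C|J_0|^{-1}\int|g|^2dF$. This proves (C.1).

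In (C.2), the last term has mean zero given the main block. Hence

$$EU_f(\beta)=U(\beta)+\int\{\mu(t;\beta)-\hat\mu(t)\}\,\omega(t;\beta)^{M+1}dF(t).$$

The integral has norm at most $C\vartheta^{M+1}\le n^{-2}$, because $M\ge\log^2n$.

For unit $u$, (A.2) gives $E|\varphi_{u,\beta}|^2\le C$ and $\sup_tE|Q(t)|^2\le C$. The variance bound now follows from (C.2) and (C.1). ∎

**Proof of Lemma 2.** *The coefficients.* Let $\tilde\ell_n$ be $\ell_n$ with $\max\{S^{(0)}_{I_2},1/B\}$ replaced by $s^{(0)}$. It is an i.i.d. average with mean $\ell$.

The function $\log s^{(0)}(t;\cdot)$ is $B$-Lipschitz on $|\beta|\le L$. With Assumption 2, this shows that the increments of $\tilde\ell_n-\ell$ have sub-Gaussian norm at most $C|\beta-\beta'|/\sqrt{n_0}$. By (F1) and (A.1), the oscillation of $\tilde\ell_n-\ell$ on the ball is at most $C\gamma^8$ with probability tending to one.

Next, let $S^\circ$ and $s^\circ$ be $S^{(0)}_{I_2}$ and $s^{(0)}$ with $e^{\beta^\top Z}$ replaced by $\min(e^{\beta^\top Z},\gamma^{-4})$. By (A.2), $s^{(0)}-s^\circ\le C\gamma^4$. Put

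$$\Gamma(t)=\sup_{|\beta|\le L}|S^\circ(t;\beta)-s^\circ(t;\beta)|\le\gamma^{-4}.$$

We have $Y\min(e^{\beta^\top Z},\gamma^{-4})=Y+g(\beta^\top YZ)$, where $g(y)=\min(e^y,\gamma^{-4})-1$ is $\gamma^{-4}$-Lipschitz. Also $E|YZ|^2\le Cp$. So (F3) gives

$$E\Gamma(t)\le C\gamma^{-4}\sqrt{p/n_0}\le C\gamma^4 .$$

Replacing one subject of $I_1\cup I_2$ changes $\int\Gamma\,d\bar N_{I_1}$ by at most $\gamma^{-4}/n_0$. By the Efron–Stein inequality its variance is at most $\gamma^{-8}/n_0\le\gamma^8/\sqrt n$. Thus $\int\Gamma\,d\bar N_{I_1}\le C\gamma^4$ with probability tending to one. Since

$$\log s^{(0)}-\log\max\{S^{(0)}_{I_2},1/B\}\le B\,(s^{(0)}-S^{(0)}_{I_2})_+\le B\,(C\gamma^4+\Gamma),$$

on this event $\ell_n\ge\tilde\ell_n-C\gamma^4$ throughout the ball.

At the single point $\beta^*$,

$$E|\ell_n(\beta^*)-\tilde\ell_n(\beta^*)|\le B\int E|S^{(0)}_{I_2}-s^{(0)}|\,dF\le Cn_0^{-1/2}=o(\gamma^4).$$

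Combining these three bounds with $\ell_n(\hat\beta)\le\ell_n(\beta^*)$ gives $\ell(\hat\beta)-\ell(\beta^*)\le C\gamma^4$ with probability tending to one. The quadratic growth of $\ell$ then gives $|\hat\beta-\beta^*|\le C\gamma^2$.

*The centering.* Condition on $\hat\beta$, and evaluate all population functions there. Truncation at $1/B$ does not increase the distance to $s^{(0)}$, and projection onto the ball does not increase the distance to $\mu$. Hence

$$|\hat s-s^{(0)}|\le|S^{(0)}_{I_3}-s^{(0)}|,\qquad|\hat\mu-\mu|\le B\,|S^{(1)}_{I_3}-s^{(1)}|+C\,|\hat s-s^{(0)}| .$$

By (A.2), $E\zeta\le Cp/n_0\le C\gamma^{16}$. Also $E\int|\hat s-s^{(0)}|\,dF\le Cn_0^{-1/2}$, so $\int|\hat s-s^{(0)}|\,dF\le\gamma^4$ with probability tending to one.

*The information.* Condition also on $\hat s$. The summands of $\hat H$ are i.i.d. In each, the event time of subject $i$ is independent of subjects $j$ and $k$, and the weight vanishes unless both are at risk. By Assumption 2, their quadratic forms in unit vectors have sub-exponential norm at most $C\gamma^{-4}$. So (F2) and (A.1) give $\|\hat H-E\hat H\|\le C\gamma^4$ with probability tending to one.

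Since $w-\min(w,\gamma^{-4})\le\gamma^4w^2$, (A.2) shows that removing the truncation changes $E\hat H$ by at most $C\gamma^4$ in operator norm. Without truncation the mean is

$$\int\Big(\frac{s^{(0)}}{\hat s}\Big)^2\Big(\frac{s^{(2)}}{s^{(0)}}-\mu\mu^\top\Big)dF .$$

The same integral without the first factor is $H(\hat\beta)$. The two differ in operator norm by at most $C\int|\hat s-s^{(0)}|\,dF\le C\gamma^4$. Taking $\mathcal G$ to be the intersection of the events above completes the proof. ∎
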